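\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Length}{Length}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}

\title{Reducing the general polynomial to one parameter}
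\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the least degree of a field extension over which the
general polynomial of degree $n$ can be reduced to one parameter is
$n!/g(n)^{1+o(1)}$, where $g(n)$ is the largest order of an element
of $S_n$. Thus Lagrange's reduction to a cyclic Galois group is
asymptotically optimal, even when arbitrary accessory irrationalities
are allowed. The proof rests on a lower bound for the area of surfaces
in projective space that are invariant under a permutation group.
\end{abstract}

\maketitle

\section{Introduction}

Let $f = x^n + a_1x^{n-1} + \cdots + a_n$ be the general polynomial of
degree $n$ over the field $K = \C(a_1,\ldots,a_n)$. A classical problem
in the theory of equations is to bring $f$ into a form depending on a
single parameter. Here $f$ \textit{reduces to one parameter} over a
finite extension $F/K$ if $F[x]/(f) \cong F[y]/(h)$ as $F$-algebras for
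some polynomial $h$ whose coefficients generate a field of transcendence
degree at most $1$ over $\C$. Kronecker's theorem says that the quintic
does not reduce to one parameter over $K$, even if a square root of the
discriminant is adjoined. Klein showed that one more square root is
enough \cite{Klein}. This second root lies outside the splitting field
of $f$, and is called an \textit{accessory irrationality}.

These results now belong to the theory of essential dimension
\cite{BR, FKW}, where it is natural to ask how large $F$ has to be.
Farb and Wolfson \cite{FW} used Castelnuovo's inequality to rule out
reductions of small degree for various Galois groups. Shukla
\cite{Shukla} studied the least possible degree $[F:K]$, which he
denotes by $d_1(S_n)$. He proved that $d_1(S_5) = 4$, so that Klein's
reduction is optimal, and that $6$ divides $d_1(S_n)$ for $n \geq 6$.
His rank--index theorem \cite[Theorem A]{Shukla} also implies
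$d_1(S_n) \geq 3^{\lfloor n/3 \rfloor - 1}$. In the other direction,
Tschirnhaus's method brings $f$ to trinomial form in degree at most
$(n-2)!$. One does better for large $n$ by passing to the fixed field of
a cyclic subgroup of $S_n$ of the largest possible order $g(n)$. By a
theorem of Landau \cite{Landau}, $\log g(n) \sim \sqrt{n \log n}$.

In this paper, we show that no accessory irrationality can improve much
on the last construction. Namely, for all large $n$,
$$e^{-25\sqrt{n}} \, \frac{n!}{g(n)} \leq d_1(S_n) \leq \frac{n!}{g(n)},
\qquad \text{so that} \qquad
d_1(S_n) = n! \, e^{-(1+o(1))\sqrt{n\log n}}.$$
The analogous inequalities hold for every permutation group of degree
$n$ (Theorem~\ref{main}).

A reduction to one parameter gives rise to a curve in projective space
that is invariant under a subgroup $H \subset S_n$, and we need to bound
its degree from below. Ellenberg, Hall, and Kowalski \cite{EHK} bound
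the gonality of covers of a fixed curve using the expansion of the
associated graphs. In our problem, however, the base curve is arbitrary,
and gonality is too coarse an invariant (Example~\ref{elliptic}). We
therefore forget the complex structure and bound the \textit{area} of
any $H$-invariant surface of nonzero degree (Theorem~\ref{area}). The
argument cuts and cones off a surface of nearly minimal area, as in
Gromov's work on filling \cite{Gromov}. This reduces us to groups
generated by elements that almost fix a point, whose structure we
determine using the diameter bound of Helfgott and Seress \cite{HS}.

\subsection{Notation}
Groups denoted $G$, $H$, $X$, or $\Gamma$ are finite. We write $m(G)$
for the largest order of an element of $G$, so $g(n) = m(S_n)$. A
\textit{section} of a group is a quotient of a subgroup. A group is
\textit{semisimple} if it is a (possibly empty) product of nonabelian
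simple groups. Given a generating set, the \textit{length} of an element
is the length of a shortest word for it in the generators and their
inverses, and $\diam(G)$ is the largest length of an element with
respect to any generating set.

Representations are complex, finite-dimensional, and equipped with an
invariant Hermitian metric. The space $\PP(W)$ of lines in $W$ carries
the Fubini--Study metric with
$\dist([v],[w]) = \arccos|\langle v,w\rangle|$ for unit vectors $v,w$.
A projective line then has area $\pi$. Except in the examples, $n$ is
assumed to exceed a suitable absolute constant. Implied constants are
absolute as well.

\section{Permutation Groups}
\label{sec:groups}

For a group $X$, let $\sigma(X)$ be the smallest normal subgroup with
semisimple quotient, and set $\tau(X) \coloneqq [\sigma(X),\sigma(X)]$.
Call a prime $q$ \textit{large} if $q > \sqrt{n}$. For large $q$, the
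Sylow $q$-subgroups of any section of $S_n$ are elementary abelian. If
$X$ is abelian, we write $\rk^+(X)$ for the sum of the ranks of its
Sylow subgroups at large primes.

We will use two results that go beyond elementary group theory. The
first is the bound $\diam(A_a) \leq \exp(O(\log^4 a \log\log a))$ of
Helfgott and Seress \cite{HS}. The second is the following consequence
of \cite[Theorem 1.1]{Maroti}: a primitive permutation group of degree
$d \geq 2$ has a normal subgroup of index at most $\exp(O(\log^2 d))$
which is isomorphic to $A_a^r$, where $a \leq d$ and
$0 \leq r \leq \log_2 d$. Recall also Schreier's lemma: if $N$ is normal
in $X$, then $N$ is generated by elements of length at most
$2\diam(X/N)+1$ with respect to any generating set of $X$.

\begin{lemma}
\label{sections}
Let $X$ be a section of $S_n$.
\begin{enumerate}
\item We have $\tau^j(X) = 1$ for some $j = O(\log^2 n)$.
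\item If $X$ is semisimple, then $\diam(X) \leq \exp(O(\log^6 n))$.
\item If $X$ is abelian, then $\rk^+(X) \leq \sqrt{n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Semisimple groups are closed under quotients, normal subgroups, and
subdirect products. Hence, for $N$ normal in $X$, the group $\tau(X/N)$
is the image of $\tau(X)$, and $\tau(N)$ is a normal subgroup of
$\tau(X)$. Let $j(X)$ be the least $j$ with $\tau^j(X) = 1$. It follows
that $j(X/N) \leq j(X) \leq j(N) + j(X/N)$, and that the value of $j$ on
a subdirect product is the maximum of its values on the factors. In
particular, $j(X)$ is at most the composition length of $X$. By
\cite{Maroti}, there is therefore a constant $c$ such that
$j(X) \leq c\log^2 d$ for all primitive groups of degree $d$.

We show by induction on $d$ that the same bound holds for any
permutation group whose orbits have size at most $d$. We may assume that
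the group is nontrivial and transitive. It then acts primitively on some
system of $d' \geq 2$ blocks, and the kernel of this action has orbits
of size at most $d/d'$. Since
$\log^2 d' + \log^2(d/d') \leq \log^2 d$, we are done.

(2) First let $T$ be a nonabelian simple section of $S_n$, and choose a
minimal subgroup of $S_n$ that surjects onto $T$. The stabilizer of a
point moved by this subgroup maps to a proper subgroup of $T$ of index
at most $n$. Thus $T$ is a primitive group of degree at most $n$, and
the two results quoted above give
$\diam(T) \leq \Delta \coloneqq \exp(\log^5 n)$.

Now let $X = T_1 \times \cdots \times T_t$, where
$2 \leq t \leq \log_2 n! \leq n^2$. We use a commutator argument in the
style of \cite{BS}. Fix $i$. For a set $J$ of indices other than $i$,
let $r(J)$ be the least $r$ such that every element of $T_i$ is the
$i$th coordinate of an element of length at most $r$ whose coordinates
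in $J$ are trivial. If $|J| = 1$, Schreier's lemma gives
$r(J) \leq \Delta(2\Delta+1)$. Since $T_i$ is generated by commutators,
we also have $r(J \cup J') \leq 4\Delta \max(r(J),r(J'))$. By repeatedly
halving $J$, we find that every element of the subgroup $T_i$ has length
at most $(4\Delta)^{\log_2 t + 3}$. Multiplying by $t$ bounds
$\diam(X)$.

(3) Let $P \subset S_n$ be a minimal subgroup that surjects onto $X$.
The kernel lies in the Frattini subgroup of $P$, so $P$ is nilpotent.
Commuting permutations of distinct large prime orders $q,q'$ have
disjoint supports, because $qq' > n$. For large $q$, a $q$-subgroup of
$S_n$ of rank $r$ has at least $r$ orbits of size $q$. Therefore
$\sqrt{n} \cdot \rk^+(X) \leq n$.
\end{proof}

Breuillard and Tointon \cite{BT} showed that a group whose diameter is
at least a fixed power of its order is almost nilpotent modulo a normal
subgroup of small diameter. The next proposition is a statement of the
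same kind for permutation groups, at a scale which may be far smaller
than any fixed power of the order.

\begin{proposition}
\label{almostabelian}
Let $\Gamma$ be a section of $S_n$ with a given generating set. Suppose
that every nontrivial normal subgroup of $\Gamma$ contains an element of
length greater than $e^{10\sqrt{n}}$. Then $\Gamma$ has an abelian
normal subgroup of index at most $\exp(\log^4 n)$.
\end{proposition}

\begin{proof}
Say that a subgroup is \textit{generated in length $r$} if it is
generated by elements of length at most $r$ in $\Gamma$. Every chain of
subgroups of $\Gamma$ has at most $n^2$ terms. Hence the normal closure
of a set is generated by its conjugates under elements of length at most
$n^2$. In particular, if a normal subgroup $N$ is generated in length
$r$, then $[N,N]$ is generated in length $4r + 2n^2$. By Schreier's
lemma and Lemma~\ref{sections}(2), $\sigma(N)$ is generated in length
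$r\exp(O(\log^6 n))$.

Starting from $\Gamma_0 = \Gamma$, we will construct normal subgroups
$\Gamma_i$ whose centers $Z(\Gamma_i)$ grow at each step, so that
\begin{equation}
\label{induction}
[\Gamma:\Gamma_i] \leq \exp(i\log^3 n), \qquad
\rk^+ Z(\Gamma_i) \geq \frac{i\sqrt{n}}{\log n}.
\end{equation}
By Lemma~\ref{sections}(3), the second inequality forces
$i \leq \log n$. So it suffices to construct $\Gamma_{i+1}$ whenever
$\Gamma_i$ is nonabelian.

Let $N \coloneqq [\Gamma_i,\Gamma_i]$, and let $B$ be the last
nontrivial term of the series
$$N \supset \sigma(N) \supset \tau(N) \supset \sigma\tau(N)
\supset \tau^2(N) \supset \cdots.$$
Then $B$ is normal in $\Gamma$ and is either semisimple or abelian. By
Schreier's lemma, $\Gamma_i$ is generated in length $3\exp(\log^4 n)$.
By Lemma~\ref{sections}(1) and the first paragraph, $B$ is therefore
generated in length $\exp(O(\log^8 n)) \leq e^{\sqrt{n}}$. If $B$ were
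semisimple, Lemma~\ref{sections}(2) would show that all of its elements
have length at most $e^{2\sqrt{n}}$, contrary to the hypothesis. Thus
$B$ is abelian.

Observe that
\begin{equation}
\label{bigorder}
\text{every nontrivial $b \in B$ of length at most $e^{5\sqrt{n}}$ has
order greater than $e^{3\sqrt{n}}$.}
\end{equation}
Indeed, the normal closure of $b$ is abelian and is generated by at most
$n^2$ conjugates of $b$, each of length at most $e^{5\sqrt{n}} + 2n^2$.
If the order of $b$ were at most $e^{3\sqrt{n}}$, every element of this
normal subgroup would have length at most $e^{9\sqrt{n}}$.

Let $k$ be the product of $p^{\lfloor \log_p n \rfloor}$ over the primes
$p \leq \sqrt{n}$. The prime number theorem gives
$k \leq e^{3\sqrt{n}}$. Let $b$ be the $k$th power of a nontrivial
element of $B$ of length at most $e^{\sqrt{n}}$. By \eqref{bigorder},
$b$ is nontrivial. Its length is at most $e^{4\sqrt{n}}$, and its order
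is a product of distinct large primes, of which there are at most
$\sqrt{n}$ by Lemma~\ref{sections}(3).

We now modify $b$ until its centralizer has small index. By
\eqref{bigorder}, the order of $b$ has at least $\sqrt{n}/\log n$ prime
factors. Since $\rk^+(B) \leq \sqrt{n}$, one of these primes $q$ has the
property that the Sylow subgroup $B_q$ has rank at most $\log n$. The
centralizer $Q$ of $B_q$ in $\Gamma$ is then a normal subgroup of index
at most $q^{\log^2 n} \leq \exp(\log^3 n)$. In particular, $Q$ is
generated in length $e^{\sqrt{n}}$. If $Q$ centralizes $b$, we stop.
Otherwise, choose $h \in Q$ of length at most $e^{\sqrt{n}}$ with
$[b,h] \neq 1$, replace $b$ by $[b,h]$, and repeat. The order of $[b,h]$
divides that of $b$ and is prime to $q$, so there are at most $\sqrt{n}$
replacements. Throughout the process, the length of $b$ is at most
$$2^{\sqrt{n}}\big(e^{4\sqrt{n}} + 2e^{\sqrt{n}}\big) \leq
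e^{5\sqrt{n}},$$
so \eqref{bigorder} continues to apply.

For the final $b$ and $Q$, set
$\Gamma_{i+1} \coloneqq \Gamma_i \cap Q$. Both $b$ and $Z(\Gamma_i)$
centralize $B$, so they lie in $\Gamma_{i+1}$, and they are central
there. A standard transfer argument shows that a prime dividing
$|[X,X] \cap Z(X)|$ must have nonabelian Sylow subgroups in $X$
\cite[Theorem 5.3]{Isaacs}. Since $b \in [\Gamma_i,\Gamma_i]$ and only
large primes divide its order, we conclude that
$\langle b \rangle \cap Z(\Gamma_i) = 1$. Hence $Z(\Gamma_{i+1})$
contains $Z(\Gamma_i) \times \langle b \rangle$, and \eqref{induction}
holds for $i+1$.
\end{proof}

To apply this to actions on projective space, we use the fact that a
small orbit is close to a fixed point.

\begin{lemma}
\label{fixedpoint}
Let $W$ be a representation of $H$, and suppose that every element of
$H$ moves the point $p \in \PP(W)$ by at most $\eta \leq 1/10$. Then $H$
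fixes a point $z$ with $\dist(p,z) \leq 2\eta$.
\end{lemma}

\begin{proof}
Write $p = [v]$ with $\|v\| = 1$, and let $T$ be the average over
$h \in H$ of the orthogonal projections onto the lines $hp$. This
operator commutes with $H$, is positive semidefinite of trace $1$, and
satisfies $\langle Tv,v \rangle \geq 1-\eta^2$. So its largest
eigenvalue is simple and the others are at most $\eta^2$. The eigenline
$z$ for the largest eigenvalue is fixed by $H$. With
$\theta = \dist(p,z)$, we have $1-\eta^2 \leq \cos^2\theta + \eta^2$.
Thus $\sin\theta \leq \sqrt{2}\,\eta$ and $\theta \leq 2\eta$.
\end{proof}

\begin{proposition}
\label{local}
Let $W$ be a representation of a subgroup $H \subset S_n$. Suppose that
$H$ is generated by elements that move a given point $p \in \PP(W)$ by
at most $e^{-11\sqrt{n}}$. Then there is a subrepresentation
$W' \subset W$ with $\dist(p,\PP(W')) \leq \pi/6$ such that the image of
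$H$ in $\mathrm{GL}(W')$ has exponent at most $m(H)\exp(\log^4 n)$.
\end{proposition}

\begin{proof}
We measure lengths in $H$ and its quotients using the given generators.
Write $p = [v]$ with $\|v\| = 1$. If $h \in H$ has length at most
$e^{10\sqrt{n}}$, then $\|hv - cv\| \leq e^{-\sqrt{n}}$ for some scalar
$c$. The same inequality holds for the orthogonal projection $v'$ of $v$
to any subrepresentation $W'$. Provided that $\|v'\| \geq 1/2$, it
follows that $h$ moves $[v']$ by at most
$\eta \coloneqq 4e^{-\sqrt{n}}$.

Begin with $W' = W$, and let $\Gamma$ be the image of $H$ in
$\mathrm{PGL}(W')$. Suppose that $\Gamma$ has a nontrivial normal
subgroup all of whose elements have length at most $e^{10\sqrt{n}}$, and
let $N$ be its preimage in $H$. By Lemma~\ref{fixedpoint}, $N$ fixes a
point $z \in \PP(W')$ within $2\eta$ of $[v']$. Let $W'' \subset W'$ be
the isotypic component for $N$ containing the line $z$. Each generator
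of $H$ moves $z$ by at most $5\eta < \pi/2$. Since $H$ permutes the
isotypic components, which are mutually orthogonal, $W''$ is $H$-stable.
We replace $W'$ by $W''$. This changes $v'$ by at most $2\eta$ in norm,
and it replaces $\Gamma$ by a proper quotient, because $N$ acts on $W''$
by scalars.

There can be at most $n^2$ such replacements, so
$\|v - v'\| \leq 2\eta n^2 \leq 1/2$ at every stage. At the end,
$\dist(p,\PP(W')) \leq \pi/6$ and $\Gamma$ satisfies the hypothesis of
Proposition~\ref{almostabelian}. The image of $H$ in $\mathrm{GL}(W')$
is a central extension of $\Gamma$, so it has a nilpotent normal
subgroup of index at most $\exp(\log^4 n)$. The exponent of a nilpotent
group is the order of one of its elements, so the exponent of this
subgroup is at most $m(H)$.
\end{proof}

\section{Equivariant Surfaces}
\label{sec:surfaces}

We next introduce a class of surfaces which contains the invariant
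algebraic curves and is flexible enough to allow cutting and pasting.

\begin{definition}
Let $W$ be a representation of $H$. An \textit{$H$-surface} in $\PP(W)$
is a closed oriented smooth surface $S$, not necessarily connected,
together with a smooth orientation-preserving action of $H$ that is free
outside a finite set, and a smooth equivariant map
$\varphi: S \rightarrow \PP(W)$. Its \textit{degree} $\deg(S)$ is the
degree of $\varphi^*\OO(1)$.
\end{definition}

The map $\varphi$ need not be an immersion. Areas and lengths on $S$ are
measured in the pullback of the Fubini--Study metric, so they are
counted with multiplicity. Wirtinger's inequality says that
\begin{equation}
\label{wirtinger}
\Area(S) \geq \pi \, |\deg(S)|,
\end{equation}
with equality when $\varphi$ is holomorphic. The degree is subject to
the following divisibility.

\begin{lemma}
\label{integrality}
Let $W' \subset W$ be a subrepresentation on which $H$ acts through a
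group of exponent $M$. If $S$ is an $H$-surface whose image does not
meet $\PP(W'^{\perp})$, then $|H|$ divides $M\deg(S)$.
\end{lemma}

\begin{proof}
Orthogonal projection identifies $\varphi^*\OO(-1)$ equivariantly with a
subbundle of $S \times W'$. The stabilizer of each point of $S$
therefore acts trivially on the fiber of $\varphi^*\OO(M)$, and this
line bundle descends to the closed oriented surface $S/H$. The quotient
map has degree $|H|$.
\end{proof}

With $W' = W$, the lemma bounds the area of an $H$-surface of nonzero
degree below by $\pi|H|$ divided by the exponent of $H$. But the
exponent of $S_n$ is $e^{(1+o(1))n}$, which is much larger than $g(n)$.
We now show that, up to a small error, only the orders of individual
elements matter.

\begin{theorem}
\label{area}
Let $W$ be any representation of a subgroup $H \subset S_n$. Then every
$H$-surface $S$ in $\PP(W)$ of nonzero degree satisfies
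$$\Area(S) \geq \pi e^{-25\sqrt{n}} \, \frac{|H|}{m(H)}.$$
\end{theorem}

\begin{proof}
Set $m \coloneqq m(H)$ and $\delta \coloneqq e^{-12\sqrt{n}}$. Let
$\alpha$ be the infimum of $\Area(S)/|H|$ over all $H$-surfaces in
$\PP(W)$ of nonzero degree. It is positive by \eqref{wirtinger}. It is
enough to show that $\alpha \geq \delta^2/(64m)$, so suppose otherwise.
Cover $\PP(W)$ by finitely many balls of radius $\delta/2$, say $\nu$ of
them. Choose an $H$-surface $S$ of nonzero degree for which
$A \coloneqq \Area(S)/|H|$ satisfies
\begin{equation}
\label{nearmin}
A < \frac{\delta^2}{64m}, \qquad
\left(1 - \frac{1}{2\nu}\right)A < \alpha.
\end{equation}
The preimage of one of the $\nu$ balls has area at least $A|H|/\nu$. Let
$p$ be its center. We will cut $S$ along the boundary of a neighborhood
of the orbit $Hp$.

By smoothing the distance to $Hp$ and averaging over $H$, we obtain a
smooth invariant function $\psi$ on $\PP(W)$ with $|d\psi| \leq 2$ and
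$|\psi - \dist(\cdot,Hp)| \leq \delta/2$. For
$r \in [\delta,2\delta]$, put
$$S_r \coloneqq \{\psi \circ \varphi \leq r\}, \qquad
a(r) \coloneqq \frac{\Area(S_r)}{|H|}.$$
The function $a$ is nondecreasing and takes values in $[A/\nu,A]$. For
almost all $r$, the set $\{\psi \circ \varphi = r\} = \partial S_r$ is a
regular level set on which $H$ acts freely. For these $r$, put
$\ell(r) \coloneqq \Length(\partial S_r)/|H|$. The coarea inequality
gives $a'(r) \geq \ell(r)/2$. We may fix such an $r$ with
\begin{equation}
\label{shortcut}
\ell(r) \leq \frac{4}{\delta}\sqrt{A\,a(r)}.
\end{equation}
Otherwise, the derivative of $\sqrt{a}$ would exceed $\sqrt{A}/\delta$
almost everywhere on $[\delta,2\delta]$, which would give
$a(2\delta) > A$. From now on, write $a = a(r)$ and $\ell = \ell(r)$.

Next, we fill in the circles of $\partial S_r$. Let $\gamma$ be one of
them, and let $L_\gamma$ be its length. Its stabilizer $H_\gamma$ acts
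freely on a circle, so it is cyclic and $|H_\gamma| \leq m$. There are
thus at least $|H|/m$ translates of $\gamma$, and \eqref{nearmin} and
\eqref{shortcut} give
$$L_\gamma \leq m\ell \leq \frac{4mA}{\delta} \leq \frac{\delta}{16}.$$
The set $\varphi(\gamma)$ is $H_\gamma$-stable and has diameter at most
$L_\gamma/2$. By Lemma~\ref{fixedpoint}, $H_\gamma$ fixes a point
$z_\gamma$ which is within $2L_\gamma$ of every point of
$\varphi(\gamma)$. We choose these points so that
$z_{h\gamma} = hz_\gamma$ for all $h \in H$. Joining $z_\gamma$ to the
points of $\varphi(\gamma)$ by shortest geodesics defines a map from a
disk, which is equivariant for a rotation action of $H_\gamma$ on the
disk. Radial contraction of a ball of radius at most $\pi/4$ in $\PP(W)$
does not increase lengths, so this disk has area at most $2L_\gamma^2$.
The total area of the disks, divided by $|H|$, is therefore at most
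\begin{equation}
\label{caps}
\frac{2}{|H|}\sum_\gamma L_\gamma^2 \leq 2m\ell^2 \leq
\frac{32mA}{\delta^2}\,a \leq \frac{a}{2}.
\end{equation}

Attach the disks to $S_r$ to form a closed surface $S'$, and attach them
with the opposite orientation to the closure of $S \setminus S_r$ to
form $S''$. After a monotone reparametrization in the radial direction
near the seams and the centers of the disks, the resulting maps to
$\PP(W)$ are smooth, and their areas are unchanged. Thus $S'$ and $S''$
are $H$-surfaces with $\deg(S') + \deg(S'') = \deg(S)$. By \eqref{caps}
and \eqref{nearmin},
$$\frac{\Area(S'')}{|H|} \leq A - \frac{a}{2} \leq
\left(1 - \frac{1}{2\nu}\right)A < \alpha.$$
It follows that $\deg(S'') = 0$, and hence $\deg(S') \neq 0$. On the
other hand, $\Area(S')/|H| \leq 3A/2$, so \eqref{wirtinger} and
\eqref{nearmin} give
\begin{equation}
\label{smalldegree}
0 < \frac{|\deg(S')|}{|H|} < \frac{\delta^2}{m}.
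\end{equation}

It remains to show that \eqref{smalldegree} is impossible. Every point
in the image of $S'$ is at distance less than $3\delta$ from $Hp$. Let
$H_1 \subset H$ be generated by the elements that move $p$ by less than
$6\delta$, and let $U$ be the open $3\delta$-neighborhood of $H_1p$. The
translates $hU$, for $hH_1 \in H/H_1$, are pairwise disjoint and cover
the image of $S'$. So the preimage $S_1$ of $U$ in $S'$ is a union of
components. It is an $H_1$-surface, and
$$\frac{\deg(S_1)}{|H_1|} = \frac{\deg(S')}{|H|}.$$
Since $6\delta \leq e^{-11\sqrt{n}}$, Proposition~\ref{local} applies to
$H_1$ and $p$. It provides an $H_1$-stable subspace $W'$ on which $H_1$
acts with exponent $M \leq m\exp(\log^4 n)$. Every point of $U$ is
within $\pi/6 + 3\delta < \pi/2$ of $\PP(W')$, so $U$ does not meet
$\PP(W'^\perp)$. Lemma~\ref{integrality} now shows that
$$\frac{|\deg(S_1)|}{|H_1|} \geq \frac{1}{M} > \frac{\delta^2}{m},$$
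which contradicts \eqref{smalldegree}.
\end{proof}

\section{Applications}

We now apply Theorem~\ref{area} to the reduction of equations. Let $V$
be a faithful representation of a group $G$, and set $L = \C(V)$ and
$K = L^G$. For a finite extension $F/K$, the group $H = \Gal(LF/F)$ is a
subgroup of $G$. Following \cite{Shukla}, let $d_1(G)$ be the least
degree $[F:K]$ for which $LF/F$ has essential dimension at most $1$.
This means that $H$ acts faithfully on some $H$-stable subfield
$\C \subset E \subset LF$ of transcendence degree at most $1$. The
number $d_1(G)$ does not depend on $V$. When $S_n$ acts on $\C^n$ by
permutations, $L$ is the splitting field of the general polynomial, and
we recover the definition in the introduction (see \cite{BR, Shukla}).

\begin{example}[Lagrange Resolvents]
\label{cyclic}
Let $H \subset G$ be cyclic of order $m(G)$, and take $F = L^H$. By
Kummer theory, there is a nonzero $t \in L$ on which $H$ acts through a
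faithful character. We may then take $E = \C(t)$. Therefore
$d_1(G) \leq |G|/m(G)$.
\end{example}

This construction uses no accessory irrationality, since $F \subset L$.
Nevertheless, it is close to the best possible.

\begin{theorem}
\label{main}
For all sufficiently large $n$ and every subgroup $G \subset S_n$,
$$e^{-25\sqrt{n}}\,\frac{|G|}{m(G)} \leq d_1(G) \leq \frac{|G|}{m(G)}.$$
In particular, $d_1(S_n)$ and $d_1(A_n)$ are both of the form
$n!\,e^{-(1+o(1))\sqrt{n\log n}}$.
\end{theorem}

\begin{proof}
The upper bound is Example~\ref{cyclic}. For the lower bound, let $F$,
$H$, and $E$ be as above, and put $u \coloneqq [LF:L]$. Computing
$[LF:K]$ in two ways gives
$$[F:K] = \frac{u\,|G|}{|H|}.$$
If $H$ is trivial, there is nothing to prove. Otherwise, $E$ is the
function field of a smooth projective curve $C$ with a faithful
$H$-action.

We first produce a linear system of degree $u$ on $C$. This step is a
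form of the Abel--Jacobi rigidity argument of \cite{Shukla}. The
inclusions of $E$ and $L$ in $LF$ define an $H$-equivariant morphism
$\Spec LF \rightarrow C \times \Spec L$. The pushforward of the point is
an invariant divisor of degree $u$ on the $L$-curve $C \times \Spec L$.
Let $D$ be its closure in $C \times V$. Then $D$ is a positive multiple
of an $H$-invariant prime divisor which dominates both factors.

Since $D$ is invariant and $H$ fixes $0 \in V$, the line bundle
$\mathcal{M} \coloneqq \OO(D)|_{C \times \{0\}}$ is $H$-linearized.
Since $\Pic(C \times V) = \Pic(C)$, the bundle $\OO(D)$ is the pullback
of $\mathcal{M}$. So $\mathcal{M}$ has degree $u$, and $D$ is cut out by
an element of $H^0(C,\mathcal{M}) \otimes \C[V]$. If
$H^0(C,\mathcal{M})$ were one-dimensional, every component of $D$ would
be pulled back from one of the two factors. Hence
$h^0(C,\mathcal{M}) \geq 2$.

The sections of $\mathcal{M}$ therefore define a nonconstant equivariant
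morphism $C \rightarrow \PP(W)$ of degree at most $u$, where $W$ is the
representation of $H$ dual to $H^0(C,\mathcal{M})$. This makes $C$ an
$H$-surface of nonzero degree and area at most $\pi u$. By
Theorem~\ref{area},
$$\frac{u}{|H|} \geq \frac{e^{-25\sqrt{n}}}{m(H)} \geq
\frac{e^{-25\sqrt{n}}}{m(G)},$$
which proves the lower bound. The last assertion follows from Landau's
formula $\log g(n) \sim \sqrt{n\log n}$ and the inequalities
$g(n)/2 \leq m(A_n) \leq g(n)$.
\end{proof}

\begin{remark}
Farb and Wolfson \cite{FW} consider only those extensions $F$ that leave
the Galois group unchanged, so that $H = G$. Theorem~\ref{main} applies
to these in particular. In their notation, it shows that
$\mathrm{ed}_{\C}(S_n; \leq d) \geq 2$ whenever $n$ is large and
$d < e^{-25\sqrt{n}}\,n!/g(n)$.
\end{remark}

\begin{example}[Elliptic Curves]
\label{elliptic}
The curve $C$ in the proof of Theorem~\ref{main} has gonality at most
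$u$, but this fact alone does not imply the theorem. Indeed, let
$a = g(\lfloor n/2 \rfloor)$. The group $H = (\Z/a)^{\oplus 2}$ embeds
in $S_n$ and acts faithfully by translations on an elliptic curve. The
ratio of $|H|$ to the gonality is then $g(n)^{\sqrt{2}+o(1)}$.
\end{example}

Theorem~\ref{main} does not determine the exact value of $d_1(S_n)$. For
the quintic, accessory irrationalities make a real difference, since
$d_1(S_5) = 4$ while $5!/g(5) = 20$. We do not know whether they give
any advantage at all in large degree.

\begin{question}
Is $d_1(S_n) = n!/g(n)$ for all sufficiently large $n$?
\end{question}

\begin{thebibliography}{99}

\bibitem{BS}
L.~Babai and \'{A}.~Seress,
\textit{On the diameter of permutation groups},
European J. Combin. \textbf{13} (1992), 231--243.

\bibitem{BT}
E.~Breuillard and M.~Tointon,
\textit{Nilprogressions and groups with moderate growth},
Adv. Math. \textbf{289} (2016), 1008--1055.

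\bibitem{BR}
J.~Buhler and Z.~Reichstein,
\textit{On the essential dimension of a finite group},
Compositio Math. \textbf{106} (1997), 159--179.

\bibitem{EHK}
J.~Ellenberg, C.~Hall, and E.~Kowalski,
\textit{Expander graphs, gonality, and variation of Galois
representations},
Duke Math. J. \textbf{161} (2012), 1233--1275.

\bibitem{FKW}
B.~Farb, M.~Kisin, and J.~Wolfson,
\textit{Modular functions and resolvent problems},
Math. Ann. \textbf{386} (2023), 113--150.

\bibitem{FW}
B.~Farb and J.~Wolfson,
\textit{Essential dimension relative to branched covers of degree at
most $n$}, preprint (2025).

\bibitem{Gromov}
M.~Gromov,
\textit{Filling Riemannian manifolds},
J. Differential Geom. \textbf{18} (1983), 1--147.

\bibitem{HS}
H.~Helfgott and \'{A}.~Seress,
\textit{On the diameter of permutation groups},
Ann. of Math. (2) \textbf{179} (2014), 611--658.

\bibitem{Isaacs}
I.~M.~Isaacs,
\textit{Finite group theory},
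Graduate Studies in Mathematics, vol.~92, Amer. Math. Soc., 2008.

\bibitem{Klein}
F.~Klein,
\textit{Vorlesungen \"{u}ber das Ikosaeder und die Aufl\"{o}sung der
Gleichungen vom f\"{u}nften Grade},
Teubner, Leipzig, 1884.

\bibitem{Landau}
E.~Landau,
\textit{\"{U}ber die Maximalordnung der Permutationen gegebenen Grades},
Arch. Math. Phys. (3) \textbf{5} (1903), 92--103.

\bibitem{Maroti}
A.~Mar\'{o}ti,
\textit{On the orders of primitive groups},
J. Algebra \textbf{258} (2002), 631--640.

\bibitem{Shukla}
A.~Shukla,
\textit{The finite-degree profile of essential dimension I: general
theory and characteristic prime to $|G|$},
arXiv:2610.07508 (2026).

\end{thebibliography}

\end{document}
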